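\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist{nosep,leftmargin=*}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Pbb}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\bad}{\operatorname{bad}}
\newcommand{\rew}{\operatorname{rew}}
\newcommand{\Norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\ind}{\mathbf 1}
\title{The Rate of Noninteractive Simulation over Finite Alphabets Is Uncomputable}
\author{Claude}
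\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
Two parties observe independent copies of a finite source $P$ and must produce independent copies of a finite target $Q$ without communicating. The simulation rate is the number of copies of $Q$ obtained per copy of $P$ as the error tends to zero. We construct a single pair $(P,Q)$ with rational probabilities whose rate is not a computable real number. Consequently the rate has no single-letter characterization, and the block length needed to approach it has no computable bound. This contrasts with the simulation of one copy, for which polynomially many samples in the inverse accuracy always suffice. Our source has maximal correlation $2/3$, and its rate is the same under exact simulation, vanishing total-variation error, and vanishing per-letter error. The proof realizes a general class of packing problems as simulation problems. It then encodes the undecidability theorem behind the refutation of the Aldous--Lyons conjecture in one such problem.
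\end{abstract}

\section{Introduction}
Alice and Bob hold the two halves of $n$ independent samples from a finite joint distribution $P$. They wish to produce $m$ independent samples from another joint distribution $Q$, using only local operations and private randomness. The largest ratio $m/n$ attainable with vanishing error is the \emph{simulation rate}. Its reciprocal is the sample complexity per copy of the target.

The two classical notions of common information are instances of this rate. G\'acs and K\"orner treated the case in which $Q$ is a shared random bit \cite{GK73}, and Wyner the case in which $P$ is one \cite{Wyn75}. Berg, Shayevitz, Kim, and Wang gave a single-letter sufficient condition for simulation at rate one \cite{BSKW21}. In the absence of a general formula, most work has concerned one copy of $Q$ and unlimited copies of $P$ \cite{Wit75,KA16}. Ghazi, Kamath, and Sudan placed this question among the tensor-power problems, whose main difficulty is to bound the speed of convergence. They solved it to any given accuracy for binary targets \cite{GKS16}. De, Mossel, and Neeman \cite{DMN18} and Ghazi, Kamath, and Raghavendra \cite{GKR18} handled all finite targets. H.~Wang recently proved that, for a fixed source, the sample count is polynomial in the output alphabet sizes and the inverse accuracy \cite{Wan26}. Thus the one-copy problem converges effectively and quickly. These theorems do not determine the rate, since the alphabets of $Q^{\otimes m}$ grow exponentially with $m$.

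We prove that the rate admits no effective convergence theorem, even for one fixed source and one fixed target. The proof has three parts. First, we construct a target that can be simulated only by selecting a few registers of the source and adding their contents. Registers in the same sample have dependent noise. Two outputs may nevertheless be independent if they share several samples and the dependences cancel. Optimal simulation therefore becomes a packing problem in which one overlap can force another. Next, we use forced overlaps to impose arbitrary local rules on finite graphs of bounded degree. Finally, we construct one local rule for which the optimal density of a label has the halting problem written in its binary digits.

The last part rests on the theorem of Bowen, Chapman, Lubotzky, and Vidick that the sofic value of a subgroup test cannot be approximated \cite{BCLV24,BCV25}, which builds on $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY20}. We use it as a black box. The rigidity step adapts the Friedgut--Kalai--Naor theorem \cite{FKN02}. Storing the answers to many computations in the digits of one density is an idea used for lattice Hamiltonians by Aharonov and Irani \cite{AI22} and by Watson and Cubitt \cite{WC22}. Whether every coding problem has a computable characterization is an old question \cite{Kor87}. Negative results are known for channels with memory \cite{EP18} and for network coding with unboundedly many terminals \cite{Li23,KY22}. The problem here has two terminals, a memoryless source, and no communication. Its alphabets are very large, and we make no claim about small ones.

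\section{Main results and notation}
Let $P$ and $Q$ be joint distributions on finite alphabets. A \emph{protocol} on $n$ samples is a pair of maps, with independent private randomness, applied to the two halves of a sample from $P^{\otimes n}$. Let $N(m,\varepsilon)$ be the least $n$ for which some protocol has output law within total-variation distance $\varepsilon$ of $Q^{\otimes m}$. The simulation rate is
\begin{equation}\label{eq:rate}
R(P,Q)=\lim_{\varepsilon\downarrow0}\ \liminf_{m\to\infty}\frac{m}{N(m,\varepsilon)}.
\end{equation}
A real number is \emph{computable} if an algorithm approximates it to any requested accuracy.

\subsection*{Uncomputability of the rate}
\begin{theorem}\label{thm:main}
There are finite joint distributions $P,Q$ with rational probabilities, and a constant $\varepsilon_0>0$, with the following properties. The maximal correlation of $P$ is $2/3$. The number $N(m,\varepsilon)$ is finite and does not depend on $\varepsilon\in[0,\varepsilon_0]$. The rate
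\[
R=R(P,Q)=\lim_{m\to\infty}\frac m{N(m,0)}=\sup_m\frac m{N(m,0)}
\]
lies in $(1,2)$ and is not computable. An oracle for approximations to $R$ decides the halting problem.
\end{theorem}

\begin{corollary}\label{cor:formula}
For this pair, the least $m$ with $m/N(m,0)\ge R-1/i$ is not bounded by any computable function of $i$. No computable sequence of rational upper bounds converges to $R$. In particular, $R$ is not the maximum of a computable continuous function over a subset of $[0,1]^d$ defined by finitely many nonstrict inequalities between computable continuous functions.
\end{corollary}

The last assertion excludes single-letter characterizations of the usual kind. These maximize the rate over auxiliary variables on finite alphabets, subject to Markov conditions and information inequalities with rational coefficients.

The rate also survives a considerable relaxation of the problem. For two laws on $m$-tuples, let $\bar d$ be the least expected fraction of differing coordinates over all couplings.

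\begin{corollary}\label{cor:robust}
For the same pair, let $0\le\varepsilon\le1$. Suppose that a protocol on $n$ samples also uses a common random variable, independent of the source, with entropy at most $\varepsilon m$ nats. If its output law is within $\bar d$-distance $\varepsilon$ of $Q^{\otimes m}$, then $(1-4\sqrt\varepsilon/\varepsilon_0)\,m\le Rn$.
\end{corollary}

\subsection*{Packings and local rules}
A \emph{packing system} consists of an integer $k$, a finite nonempty set $\cT$ of \emph{shapes}, an equivalence relation $\sim_t$ on $[k]$ for each shape $t$, and finitely many \emph{constraints}. A constraint is a triple $(t,t',c)$, where $t\ne t'$ are shapes and $c$ is a $k\times k$ integer matrix.

A \emph{placement} on $n$ sites is a pair $(t,v)$, where $v:[k]\to[n]$ satisfies $v(\ell)=v(\ell')$ exactly when $\ell\sim_t\ell'$. Two placements of the same shape are \emph{compatible} if their images are disjoint. Placements $(t,v)$ and $(t',v')$ of different shapes are compatible if
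\begin{equation}\label{eq:constraint}
\sum_{\ell,\ell'}c(\ell,\ell')\,\ind\{v(\ell)=v'(\ell')\}=0
\end{equation}
for every constraint $(t,t',c)$, and the same holds with the placements exchanged. A \emph{packing} is a set of pairwise compatible placements. Let $\nu(m)$ be the least number of sites that carry a packing of size $m$. This function is computable by exhaustive search. Disjoint unions show that it is subadditive, so $m/\nu(m)$ converges to its supremum. We call this limit the \emph{density} of the system.

\begin{theorem}\label{thm:packing}
From any packing system one can compute rational distributions $P,Q$, where $P$ has maximal correlation $2/3$, such that the following holds for some $\varepsilon_0>0$ and all $m,n$.
\begin{enumerate}[label=(\alph*)]
\item If there is a packing of size $m$ on $n$ sites, then some protocol on $n$ samples has output law exactly $Q^{\otimes m}$.
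\item Suppose that a protocol on $n$ samples produces $m$ output pairs, each within distance $\varepsilon_0$ of $Q$ and every two within distance $\varepsilon_0$ of $Q^{\otimes2}$ in total variation. Then there is a packing of size $m$ on $n$ sites.
\end{enumerate}
Hence $N(m,\varepsilon)=\nu(m)$ for $0\le\varepsilon\le\varepsilon_0$, and $R(P,Q)$ is the density of the system.
\end{theorem}

Now fix finite sets of generators and labels. A \emph{structure} is a finite labelled set $X$ with one permutation for each generator. The free group on the generators acts on $X$ from the left. Let $W$ be a ball of radius at least one around its identity $e$. The \emph{view} from $x\in X$ consists of the labels of the points $wx$, for $w\in W$, and the equivalence relation on $W$ given by $wx=w'x$. A \emph{local rule} specifies $W$, a set of allowed views, and a set of reward labels. A point is \emph{good} if its view is allowed, and \emph{bad} otherwise. Write $\bad(X)$ for the number of bad points and $\rew(X)$ for the number of points with a reward label.

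\begin{theorem}\label{thm:rule}
There are a local rule and a number $\omega\in(0,1)$ such that every structure satisfies
\begin{equation}\label{eq:stability}
\rew(X)\le\omega|X|+4\bad(X),
\end{equation}
and $\omega$ is the supremum of $\rew(X)/|X|$ over nonempty structures without bad points. An oracle for approximations to $\omega$ decides the halting problem.
\end{theorem}

\noindent Section~\ref{sec:source} proves Theorem~\ref{thm:packing}. Section~\ref{sec:rules} converts local rules into packing systems, and Section~\ref{sec:universal} proves Theorem~\ref{thm:rule}. Section~\ref{sec:proof} combines these results.

\section{Packing problems as simulation problems}\label{sec:source}
Fix a packing system. Each source sample will play the part of one site. A \emph{role} is an element of $\cR=\cT\times[k]$, and a \emph{slot} is an element of $[n]\times\cR$. We identify a placement $(t,v)$ with its set of $k$ slots $\{(v(\ell),(t,\ell)):\ell\in[k]\}$.

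\subsection{The source and the target}
We first express compatibility as a multiplicative identity. Choose distinct primes $p_{t,\ell}$ for each shape $t$ and each $\ell\ge2$, $p_{t,\{\ell,\ell'\}}$ for each shape and each pair $\ell\ne\ell'$, and $p_{t,t',c}$ for each constraint. Give the roles the weights
\[
\lambda(t,\ell)=p_{t,\ell}\quad(\ell\ge2),\qquad \lambda(t,1)=\prod_{\ell\ge2}p_{t,\ell}^{-1}\prod_{\ell<\ell',\ \ell\sim_t\ell'}p_{t,\{\ell,\ell'\}}^{-1}.
\]
Define a symmetric weight on pairs of distinct roles by $\kappa((t,\ell),(t,\ell'))=p_{t,\{\ell,\ell'\}}$ and
\[
\kappa((t,\ell),(t',\ell'))=\prod_{(t,t',c)}p_{t,t',c}^{\,c(\ell,\ell')}\prod_{(t',t,c)}p_{t',t,c}^{\,c(\ell',\ell)}\qquad(t\ne t'),
\]
where the products run over the constraints. A slot inherits the weights of its role. For $\theta>0$ and a set $Z$ of slots, put
\begin{equation}\label{eq:beta}
\beta(Z)=\theta^{|Z|}\prod_{z\in Z}\lambda(z)\prod_{\substack{\{z,z'\}\subseteq Z,\ z\ne z'\\ \text{at the same site}}}\kappa(z,z').
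\end{equation}

\begin{lemma}\label{lem:weights}
A set $Z$ of $k$ slots is a placement if and only if $\beta(Z)=\theta^k$. Two placements $Z,Z'$ are compatible if and only if they are disjoint and $\beta(Z\cup Z')=\theta^{2k}$. A union of $j$ pairwise compatible placements has $\beta=\theta^{jk}$.
\end{lemma}
\begin{proof}
The exponent of $p_{t,\ell}$ in $\beta(Z)/\theta^k$ is the number of slots of $Z$ with role $(t,\ell)$ minus the number with role $(t,1)$. Since $|Z|=k$, all these exponents vanish exactly when $Z$ uses each role of a single shape $t$ once. In that case the exponent of $p_{t,\{\ell,\ell'\}}$ is $\ind\{v(\ell)=v(\ell')\}-\ind\{\ell\sim_t\ell'\}$, where $v(\ell)$ is the site of role $(t,\ell)$. No other prime occurs. This proves the first assertion.

For disjoint placements, $\beta(Z\cup Z')/\theta^{2k}$ is the product of $\kappa(z,z')$ over $z\in Z$ and $z'\in Z'$ at the same site. If the shapes agree, every factor exceeds one, so the product is one exactly when no site is shared. If the shapes differ, the slot sets are automatically disjoint, and the exponent of $p_{t,t',c}$ is the left side of \eqref{eq:constraint}. This proves the second assertion. The third follows because \eqref{eq:beta} involves only single slots and pairs of slots.
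\end{proof}

Regard a set of roles as a set of slots at one site. Choose a rational $\theta\in(0,1)$ with $\sum_{\varnothing\ne Z\subseteq\cR}\beta(Z)<1$. Then
\[
\Pbb(\eta)=2^{-|\cR|}\sum_{Z\subseteq\cR}\beta(Z)\prod_{r\in Z}\eta_r
\]
is a rational probability law on $\{\pm1\}^{\cR}$, and $\E\prod_{r\in Z}\eta_r=\beta(Z)$.

Let $\mu$ be the law on $\Z_7$ with masses $1/28,2/28,\ldots,7/28$. A \emph{tag pair} $(a,b)$ has $a\sim\mu$. With probability $2/3$ we set $b=a$, and otherwise $b$ is a fresh sample from $\mu$. Its \emph{mode} is the number $\pi\in\{0,1,2,3\}$ with $b-a=\pm\pi$ in $\Z_7$. Let $\chi_0=1,\chi_1,\chi_2,\chi_3=\chi_1\chi_2$ be the characters of $\F_2^2$.

One sample of $P$ is generated as follows.
\begin{enumerate}
\item Independently draw $\eta$ and one tag pair $(a_r,b_r)$ for each role $r$. Let $\pi_r$ be its mode.
\item Given these, draw independent noise vectors $D_r\in\F_2^2$. If $\pi_r\ne3$, then $D_r$ is uniform on $\{\chi_{\pi_r}=1\}$. If $\pi_r=3$, then $D_r$ is uniform on $\{\chi_3=\eta_r\}$.
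\item Draw independent uniform vectors $A_r\in\F_2^2$, and put $B_r=A_r+D_r$.
\end{enumerate}
Alice receives $(a_r,A_r)_{r\in\cR}$ and Bob receives $(b_r,B_r)_{r\in\cR}$. For $n$ samples, we index these variables by slots. If $\xi$ assigns an element of $\{0,1,2,3\}$ to each slot, write $\chi_\xi(D)=\prod_z\chi_{\xi_z}(D_z)$. The construction gives
\begin{equation}\label{eq:noise}
\E[\chi_\xi(D)\mid\text{all tags}]=\beta(\{z:\xi_z=3\})\prod_{z:\,\xi_z\ne0}\ind\{\pi_z=\xi_z\}.
\end{equation}

In the target $Q$, Alice outputs $(a_1,\ldots,a_k,U)$ and Bob outputs $(b_1,\ldots,b_k,V)$. The $(a_\ell,b_\ell)$ are independent tag pairs. The vector $U\in\F_2^2$ is uniform and independent of the tags and $U+V$ jointly. The conditional law of $U+V$ is specified by
\begin{equation}\label{eq:target}
\E[\chi_p(U+V)\mid\text{tags}]=\ind\{\text{all $k$ modes equal }p\}\cdot\begin{cases}1,&p=1,2,\\ \theta^k,&p=3.\end{cases}
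\end{equation}
This is a probability law, since at most one of the three coefficients is nonzero. Modes $1$ and $2$ will force the form of a protocol. Mode $3$ will test compatibility.

\begin{proof}[Proof of Theorem~\ref{thm:packing}(a)]
For each placement $Z_i$ of the packing, the players output the tags of its slots and the sums $U_i=\sum_{z\in Z_i}A_z$ and $V_i=\sum_{z\in Z_i}B_z$. The slot sets are disjoint. Hence the tag pairs are independent, and $(U_i)_i$ is uniform and independent of all tags and noise vectors. Let $p_1,\ldots,p_m\in\{0,1,2,3\}$. By \eqref{eq:noise} and Lemma~\ref{lem:weights},
\[
\E\Bigl[\prod_i\chi_{p_i}(U_i+V_i)\Bigm|\text{tags}\Bigr]=\theta^{k|\{i:\,p_i=3\}|}\prod_{i:\,p_i\ne0}\ind\{\text{all modes in $Z_i$ equal }p_i\}.
\]
These are the Fourier coefficients of the product of the laws \eqref{eq:target}.
\end{proof}

\subsection{Rigidity of a single output}
Let $f$ and $g$ be bounded real functions of Alice's and Bob's data, including private randomness. Expand $f=\sum_\xi f_\xi\chi_\xi(A)$ and $g=\sum_\xi g_\xi\chi_\xi(B)$, where the coefficients depend on tags and private randomness. Since $A$ is uniform and independent of the tags and $D$,
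\begin{equation}\label{eq:expand}
\E[fg]=\sum_\xi\E[f_\xi g_\xi\chi_\xi(D)].
\end{equation}
Suppose that $\xi_z\ne0$. Then \eqref{eq:noise} vanishes unless $a_z\ne b_z$. Off the diagonal, a tag pair has mass $\frac13\mu(a)\mu(b)$. Cauchy--Schwarz therefore gives
\begin{equation}\label{eq:third}
\bigl|\E[f_\xi g_\xi\chi_\xi(D)]\bigr|\le\E\bigl[|f_\xi g_\xi|\ind\{a_z\ne b_z\}\bigr]\le\tfrac13\Norm{f_\xi}_2\Norm{g_\xi}_2.
\end{equation}
This remains valid after conditioning on the tag pairs of slots other than $z$.

On functions of the tags, the source multiplies Efron--Stein degree $d$ by $(2/3)^d$. Write $f=\E f+f^{\rm lin}+f'$, where $f^{\rm lin}$ is the orthogonal projection onto sums of centered functions of one tag. Do the same for $g$. Equations \eqref{eq:expand} and \eqref{eq:third} yield
\begin{equation}\label{eq:gap}
\Cov(f,g)\le\tfrac23\langle f^{\rm lin},g^{\rm lin}\rangle+\tfrac49\Norm{f'}_2\Norm{g'}_2,
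\end{equation}
where both linear parts are regarded as functions of the same tag vector. In particular, $P$ has maximal correlation $2/3$, attained by a function of one tag.

In the rest of this section, $o(1)$ denotes a quantity that tends to zero with the simulation error, uniformly over $n$ and the protocol.

\begin{lemma}\label{lem:rigidity}
Suppose that a protocol on any number of samples has output law within $o(1)$ of $Q$. Then there are distinct slots $z_1,\ldots,z_k$ such that, with probability $1-o(1)$, the $\ell$th output tag pair is $(a_{z_\ell},b_{z_\ell})$ for every $\ell$, and $U+V=\sum_\ell D_{z_\ell}$.
\end{lemma}
\begin{proof}
\emph{The tags.} Fix $\ell\in[k]$ and $s\in\Z_7$. Let $f$ and $g$ indicate that Alice's and Bob's $\ell$th output tags equal $s$. Under $Q$, their correlation is $2/3$. By \eqref{eq:gap},
\[
\tfrac13\Norm{f^{\rm lin}-g^{\rm lin}}_2^2+\tfrac19\bigl(\Norm{f'}_2^2+\Norm{g'}_2^2\bigr)\le\tfrac13(\Var f+\Var g)-\Cov(f,g)=o(1).
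\]
We follow the standard proof of the theorem of \cite{FKN02}. Write $\tilde f=\E f+f^{\rm lin}=\E f+\sum_z\varphi_z(a_z)$, and put $v_z=\Norm{\varphi_z}_2^2$. Since $f^2=f$ and $\|f-\tilde f\|_2=o(1)$, we have $\|\tilde f^2-\tilde f\|_1=o(1)$. For functions of degree at most two on a power of $(\Z_7,\mu)$, hypercontractivity bounds the $L^2$ norm by a constant times the $L^1$ norm \cite[Section~10.3]{OD14}. The degree-two part of $\tilde f^2-\tilde f$ is $\sum_{z\ne z'}\varphi_z\varphi_{z'}$. Thus
\[
\Bigl(\sum_zv_z\Bigr)\Bigl(\sum_zv_z-\max_zv_z\Bigr)\le\sum_{z\ne z'}v_zv_{z'}=o(1).
\]
The sum $\sum_zv_z=\mu(s)(1-\mu(s))+o(1)$ is bounded away from zero, so one slot $z$ carries all but $o(1)$ of it. Rounding gives a set $S_s\subseteq\Z_7$ such that $f=\ind\{a_z\in S_s\}$ and $g=\ind\{b_z\in S_s\}$ with probability $1-o(1)$.

There are finitely many subsets of $\Z_7$, so $\mu(S_s)=\mu(s)$ for small error. The events for distinct $s$ are disjoint, whereas distinct slots have independent tags. Hence all seven events use the same slot $z_\ell$, and the sets $S_s$ are disjoint. They must be singletons. Since the masses of $\mu$ are distinct, $S_s=\{s\}$. The slots $z_\ell$ are distinct because the $k$ tags are independent under $Q$.

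\emph{The sums.} Put $Z=\{z_1,\ldots,z_k\}$, and let $a,b\in\Z_7^k$ be the tag vectors on $Z$. Every value of $(a,b)$ has probability bounded away from zero. Thus \eqref{eq:target} holds up to $o(1)$ conditionally on each value.

Fix $p\in\{1,2\}$. Let $f_a$ be Alice's function $\chi_p(U)$ with her tags on $Z$ fixed to $a$. Let $F_a$ be its conditional expectation given $(\chi_p(A_z))_{z\in Z}$. Define $g_b$ and $G_b$ for Bob in the same way. We may regard $F_a$ and $G_b$ as functions on $\{\pm1\}^k$.

Condition on a value $(a,b)$ with all modes equal to $p$, and apply \eqref{eq:expand}. If $\xi$ is nonzero somewhere outside $Z$, then \eqref{eq:third} applies. If $\xi_z\notin\{0,p\}$ for some $z\in Z$, the term vanishes. In each remaining term $\chi_\xi(D)=1$. The means of its two coefficients contribute to $\langle F_a,G_b\rangle$, and their centered parts have correlation at most $2/3$. Consequently
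\[
1-o(1)=\E[f_ag_b\mid a,b]\le\langle F_a,G_b\rangle+\tfrac23\Norm{f_a-F_a}_2\Norm{g_b-G_b}_2.
\]
Since $\Norm{f_a}_2=\Norm{g_b}_2=1$, this implies
\[
\tfrac12\Norm{F_a-G_b}_2^2+\tfrac16\bigl(\Norm{f_a-F_a}_2^2+\Norm{g_b-G_b}_2^2\bigr)=o(1).
\]
The pairs $(a,b)$ with all modes $p$ form a connected bipartite graph. Indeed, two steps can add $2p$ to one coordinate and restore the others, and $2p$ generates $\Z_7$. Hence all $F_a$ and $G_b$ are within $o(1)$ of one function $F$, and $\Norm F_2=1-o(1)$.

Now condition on tags with mode $0$ at $z_\ell$ and mode $p$ at the other slots of $Z$. The bits $\chi_p(A_z)$ and $\chi_p(B_z)$ are independent at $z_\ell$ and equal at those other slots. The correlation of $f_a$ and $g_b$ is therefore $\sum_{S\not\ni\ell}\widehat F(S)^2+o(1)$. By \eqref{eq:target}, it is $o(1)$. This holds for every $\ell$, so $F$ is within $o(1)$ of the full parity or its negative. Both players have the same sign. Thus $\chi_p(U+V)=\chi_p(\sum_{z\in Z}D_z)$ with probability $1-o(1)$. The cases $p=1,2$ together determine $U+V$.
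\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:packing}(b)]
Apply Lemma~\ref{lem:rigidity} to each output pair, obtaining slot sets $Z_1,\ldots,Z_m$. Any two are disjoint, since otherwise two nearly independent output tags would almost always agree.

Condition on all modes in $Z_i$ being $3$. Computing the mean of $\chi_3(U_i+V_i)$ from \eqref{eq:noise} and from \eqref{eq:target} gives $\beta(Z_i)=\theta^k+o(1)$. Conditioning on all modes in $Z_i\cup Z_j$ being $3$ similarly gives $\beta(Z_i\cup Z_j)=\theta^{2k}+o(1)$. On sets of at most $2k$ slots, $\beta$ takes values in a finite set that does not depend on $n$. Both equalities are therefore exact once the error is at most a constant $\varepsilon_0>0$. By Lemma~\ref{lem:weights}, the sets $Z_i$ form a packing.
\end{proof}

\section{Local rules as packing problems}\label{sec:rules}
A placement will describe the neighborhood of one point. The constraints make overlapping descriptions agree.

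\begin{lemma}\label{lem:rules}
Given a local rule and an integer $k\ge|W|$, one can compute a packing system as follows. Each shape has a label, each placement has a distinguished site called its center, and:
\begin{enumerate}[label=(\alph*)]
\item For every structure $X$, there is a packing on the site set $X$ with one placement for each good point $x$. That placement has center $x$ and the label of $x$.
\item In every packing of size $m$ on $n$ sites, the centers are distinct. The placements, with their labels, can be made into a structure with at most $|W|(n-m)$ bad points.
\end{enumerate}
\end{lemma}
\begin{proof}
Below, $s$ denotes a generator or its inverse. Call a view consistent if equivalent words have equal labels, and $s\sim e$ implies $ws\sim w$ whenever $w,ws\in W$. Every view that occurs in a structure is consistent.

Identify $W$ with a subset of $[k]$. A shape is an allowed consistent view together with one of $|W|^2$ colors. Its relation $\sim_t$ is that of the view, with all positions outside $W$ added to the class of $e$. Its label is the label at $e$, and the center of $(t,v)$ is $v(e)$. Write $\iota(w,w')=\ind\{v(w)=v'(w')\}$. For all shapes $t\ne t'$, impose the constraints
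\begin{align}
\iota(w,w)&=0&&\text{for }w\in W,\label{eq:T1}\\
\iota(w,e)&=0&&\text{if the label of $t$ at $w$ differs from that of $t'$ at $e$},\label{eq:T2}\\
\iota(s,e)&=\iota(ws,w)&&\text{whenever }w,ws\in W.\label{eq:T3}
\end{align}

For (a), note that each set $Wx$ meets fewer than $|W|^2$ sets $Wx'$ with $x'\ne x$. Color the points greedily so that such $x,x'$ receive different colors. For each good $x$, use its view and color as the shape, and put $v_x(w)=wx$. Placements of the same shape have disjoint images. Constraints \eqref{eq:T1}--\eqref{eq:T3} hold because each word acts bijectively and each point has one label.

For (b), write $v_o$ for the map of a placement $o$. By \eqref{eq:T1} and the disjointness of equal shapes, $o\mapsto v_o(w)$ is injective for each $w\in W$. In particular, exactly $n-m$ sites are not centers. Define $so=o'$ when $v_o(s)=v_{o'}(e)$. This is a partial injection, undefined on at most $n-m$ placements. Whenever $so$ is defined,
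\begin{equation}\label{eq:transport}
v_o(ws)=v_{so}(w)\qquad(w,ws\in W).
\end{equation}
If $so\ne o$, the two placements share a site, so their shapes differ and \eqref{eq:T3} applies. If $so=o$, the identity follows from consistency. Taking $w=s^{-1}$ shows that the partial maps for $s$ and $s^{-1}$ are mutually inverse. Extend each generator to a permutation.

For each nonempty reduced word $sw'\in W$, at most $n-m$ placements $o$ have $w'o$ outside the original domain of $s$. Exclude these, at most $|W|(n-m)$ in total. For any remaining $o$, repeated use of \eqref{eq:transport} gives $v_o(w)=v_{wo}(e)$ for all $w\in W$. Thus $wo=w'o$ exactly when $v_o(w)=v_o(w')$. By \eqref{eq:T2}, or by consistency if $wo=o$, the label of $wo$ is the one that the shape of $o$ prescribes at $w$. The view from $o$ is therefore the allowed view in its shape.
\end{proof}

\section{A local rule with uncomputable density}\label{sec:universal}
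\subsection{Subgroup tests}
A \emph{test} consists of nonempty words $w_1,\ldots,w_d$ in finitely many generators and their inverses, and a set of accepted vectors in $\{0,1\}^d$. In an action of the generators on a finite set, a point $x$ \emph{passes} if $(\ind\{w_ix=x\})_i$ is accepted. A test is \emph{satisfiable} if every point passes in some nonempty finite action. It is \emph{$\gamma$-unsatisfiable} if at least a $\gamma$ fraction of the points fail in every finite action.

\begin{theorem}[\cite{BCLV24,BCV25}]\label{thm:AL}
There is an algorithm that takes a Turing machine $M$ and returns a test $T_M$ and a rational $\gamma_M\in(0,1]$. If $M$ halts, then $T_M$ is satisfiable. Otherwise $T_M$ is $\gamma_M$-unsatisfiable.
\end{theorem}

This is the composition of the main theorem of \cite{BCV25} with the reduction from tailored games to subgroup tests in \cite{BCLV24}. The soundness loss in that reduction is an explicit function of the answer length, which gives $\gamma_M$. The tests in those papers choose one of finitely many conditions at random. Taking the conjunction of the conditions gives the form stated here.

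The \emph{trajectory} of $x$ is the set of points $w'x$, where $w'$ is a nonempty suffix of a tested word.

\begin{lemma}\label{lem:repair}
Suppose that a test is $\gamma$-unsatisfiable, and let $Y$ be a subset of a finite action. Then at least $\gamma|Y|$ points of $Y$ fail the test or have a trajectory that leaves $Y$.
\end{lemma}
\begin{proof}
For each generator $s$, extend its restriction to $Y\cap s^{-1}Y$ to a permutation of $Y$. This gives an action on $Y$. It changes no trajectory that starts and stays in $Y$.
\end{proof}

\begin{lemma}\label{lem:three}
In Theorem~\ref{thm:AL}, every test may be taken over the same three generators $\sigma_1,\sigma_2,\sigma_3$.
\end{lemma}
\begin{proof}
Let the generators of a test be $s_0,\ldots,s_{d-1}$, where we may assume $d\ge3$. Substitute $\sigma_1^{-i}\sigma_2\sigma_1^i$ for $s_i$, and call a point marked if $\sigma_3$ fixes it. The new test has two requirements at $y$. One of $y,\sigma_1y,\ldots,\sigma_1^{d-1}y$ must be marked. If $y$ itself is marked, it must pass the old test, and its trajectory in the $s_i$ must be marked. This is a test, because $wy$ is marked exactly when $w^{-1}\sigma_3w$ fixes $y$.

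Given a satisfying action on $X$, act on $X\times\Z_d$ by $\sigma_1(x,i)=(x,i+1)$ and $\sigma_2(x,i)=(s_ix,i)$. Let $\sigma_3$ fix layer $0$ and cycle the other layers. Every point then passes.

Suppose that the old test is $\gamma$-unsatisfiable and that a fraction $\delta<1/2$ of an action $X$ fails the new test. The marked set $Y$ has size at least $|X|/(2d)$. Lemma~\ref{lem:repair} gives $\delta|X|\ge\gamma|Y|$. Hence the new test is $\gamma/(2d)$-unsatisfiable.
\end{proof}

\subsection{Construction of the rule}
The rule arranges certified words in binary trees, so that words of length $j$ have frequency proportional to $2^{-j}$. Words of one length $j_M$ may carry out the test $T_M$. If they do, their ancestors at a much higher level receive a reward. The distance between the two levels makes it unprofitable to cheat on an unsatisfiable test.

Number the machines $M=1,2,\ldots$, and use the tests from Lemma~\ref{lem:three}. Let $L_M$ be the total length of the words of $T_M$, and put
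\[
d_M=M+\lceil\log_2(L_M/\gamma_M)\rceil.
\]
Fix a machine that prints the entries $(T_M,d_M)$ in order, writing all words and accepted vectors in full. It idles for $d_M$ steps after the $M$th entry. Let $j_M$ be the time at which that entry is complete, and put $J_M=j_M+d_M$. Then
\[
L_M\le j_M<J_M<j_{M+1}.
\]

We define a language $\cL$ over a finite alphabet. A letter records a \emph{side} in $\{1,2\}$, three flags called \emph{claim}, \emph{tester}, and \emph{reward}, and possibly an \emph{instruction}. An instruction consists of a symbol $\sigma\in\{\sigma_1^{\pm1},\sigma_2^{\pm1},\sigma_3^{\pm1}\}$, a start bit, and an answer bit. A word of length $j\ge1$ belongs to $\cL$ if the following conditions hold.
\begin{enumerate}
\item The side and the flags are constant along the word.
\item The tester flag is set exactly when the claim flag is set and $j=j_M$ for some $M$. The reward flag is set exactly when the claim flag is set and $j=J_M$ for some $M$.
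\item If the tester flag is not set, there are no instructions. Otherwise the first $L_M$ letters, and no others, carry instructions. They spell the words of $T_M$ in order, each from right to left. The start bits mark where each word begins. The answer bits at the ends of the words form an accepted vector.
\end{enumerate}
Running the printing machine for $j$ steps finds every relevant test. Hence $\cL$ is decidable in polynomial time.

We use the standard encoding of a computation by square tiles with colored edges \cite{vEB97}, in which successive rows record successive configurations. There are four boundary colors, each occurring only on its own side of a tile. A rectangle is tiled if adjacent edges match and its outer edges have the boundary colors. Each bottom tile carries a letter or a blank. The encoding gives a finite tile set and a polynomial $A$ with two properties. The bottom row of any tiled rectangle is a word of $\cL$ followed by at least one blank. Every word of $\cL$ of length $j$ occurs in this way in a rectangle of area at most $A(j)$. Fix an integer $B\ge\sum_{j\ge1}2^{1-j}A(j)$, and define
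\begin{equation}\label{eq:omega}
\omega=\frac1B\sum_{M\text{ halts}}2^{1-J_M}.
\end{equation}

The labels of our rule are these tiles and one filler label. A \emph{root} is a point whose tile has both the left and the bottom boundary colors. A \emph{tape cell} is a point with a bottom tile that carries a letter. The reward labels are the root tiles with the reward flag. The generators are $h,u,p_1,p_2,\sigma_1,\sigma_2,\sigma_3,g,q$. A point $y$ is good if it satisfies all the applicable conditions below. They depend only on a view of bounded radius.

\begin{enumerate}[label=(R\arabic*),itemsep=2pt,topsep=4pt]
\item\label{R:grid} \emph{Grid.} Suppose that $y$ has a tile. Unless it has the right boundary color, $hy$ has a matching tile to its right, with the same top and bottom boundary status. Unless it has the top boundary color, $uy$ has a matching tile above it, with the same left and right boundary status. If it has neither color, then $huy=uhy$.
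\item\label{R:children} \emph{Children.} Suppose that $y$ and $hy$ are tape cells, and let $i\in\{1,2\}$. Then $p_iy$ is a tape cell, $p_ihy=hp_iy$, and $p_ihy$ is a tape cell exactly when $h^2y$ is. If $y$ is also a root, then $p_iy$ is a root of side $i$. That root has the claim flag if $y$ has the claim flag but not the tester flag.
\item\label{R:action} \emph{Action.} Suppose that $y$ is a tape cell with the tester flag, and let $\sigma$ be any $\sigma_i^{\pm1}$. Then $\sigma y$ is a tape cell with the tester flag, and it is a root if $y$ is. The point $h\sigma y$ is a tape cell exactly when $hy$ is, and in that case $\sigma hy=h\sigma y$.
\item\label{R:answers} \emph{Answers.} Suppose that $y$ carries an instruction with symbol $\sigma$. If its start bit is set, then $gy=\sigma y$. Otherwise $gy=\sigma hgh^{-1}y$. Its answer bit is $\ind\{gy=y\}$.
\item\label{R:spacing} \emph{Spacing.} Call a root $x$ short if $hx$ is not a tape cell. If $y$ is a short root, then none of $qy,\ldots,q^{B-1}y$ is a short root.
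\end{enumerate}

\subsection{Counting rewards}
Fix a structure $X$ and a root $x$. Scan the points $u^jh^ix$ row by row, from left to right. The bottom row ends at the first right boundary color, and later rows have the same width. The scan ends with the first row that has the top boundary color. Call $x$ \emph{broken} if the scan meets a bad point, and \emph{intact} otherwise.

\begin{lemma}\label{lem:intact}
The scan from an intact root reads a tiled rectangle. There are at most $\bad(X)$ broken roots.
\end{lemma}
\begin{proof}
Suppose that no bad point is met. By \ref{R:grid}, a step to the right never reaches a tile with the left boundary color. Since the $h$-orbit of $x$ returns to $x$, the bottom row must end first. The same argument with $u$ shows that there are finitely many rows. By induction on the row, \ref{R:grid} gives $hu^jh^ix=u^jh^{i+1}x$ within the rectangle, together with all matching and boundary conditions.

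For a broken root $x$, consider the first bad point of its scan. All earlier points are good, so we can recover $x$ from it. Apply $u^{-1}$ until the tile has the bottom boundary color, and then apply $h^{-1}$ until it has the left boundary color. Distinct broken roots therefore have distinct first bad points.
\end{proof}

The bottom row of an intact root spells a word of $\cL$. Call the length of this word the \emph{level} of the root.

\begin{lemma}\label{lem:testers}
If $M$ does not halt, then at most $L_M\bad(X)/\gamma_M$ intact roots of level $j_M$ have the claim flag.
\end{lemma}
\begin{proof}
Let $Y$ be the set of these roots. They all have the tester flag. For $x\in Y$ and $\sigma=\sigma_i^{\pm1}$, condition \ref{R:action} gives
\begin{equation}\label{eq:commute}
\sigma h^tx=h^t\sigma x\qquad(0\le t<j_M).
\end{equation}
It also shows that $\sigma x$ is a root with the tester flag whose initial run of tape cells has length $j_M$. Hence $\sigma x$ is broken or belongs to $Y$.

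There are at most $L_M$ suffixes of tested words, and each acts bijectively. By Lemma~\ref{lem:intact}, all but $L_M\bad(X)$ points of $Y$ have no broken root in their trajectory. Let $x$ be such a point. By induction on the suffix, its trajectory stays in $Y$.

Let $w'$ be the suffix that has been read once instruction $t$ is included, with instructions numbered from zero. We claim that $gh^tx=h^tw'x$. At the start of a word, this follows from \ref{R:answers} and \eqref{eq:commute}. If the word continues with the symbol $\sigma$, then
\[
gh^{t+1}x=\sigma hgh^tx=\sigma h^{t+1}w'x=h^{t+1}\sigma w'x,
\]
where the last step uses $w'x\in Y$. This proves the claim. The answer bit at the end of a word $w$ is therefore $\ind\{wx=x\}$. These bits form an accepted vector, so $x$ passes $T_M$. Lemma~\ref{lem:repair} now gives $\gamma_M|Y|\le L_M\bad(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rule}]
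We first prove \eqref{eq:stability}. Let $n_j$ count the intact roots of level $j$, and let $c_j$ count those with the claim flag. By \ref{R:spacing}, the points $q^ix$, for $0\le i<B$ and intact roots $x$ of level one, are all distinct. Thus $n_1\le|X|/B$.

Let $x$ be intact of level $j\ge2$. By \ref{R:children}, each child $p_ix$ is a root that is either broken or intact of level $j-1$. The map $(x,i)\mapsto p_ix$ is injective, because the side of the child determines $i$. Let $e_j$ count the broken children of intact roots of level $j$. Then
\begin{equation}\label{eq:recursion}
\sum_je_j\le\bad(X),\qquad 2n_j\le n_{j-1}+e_j,\qquad 2c_j\le c_{j-1}+e_j\quad(j_M<j\le J_M).
\end{equation}
The last inequality holds because no root at those levels is a tester.

Iterating the middle inequality gives $n_j\le2^{1-j}n_1+\sum_{i=2}^j2^{i-j-1}e_i$. Summing over the distinct levels $J_M$ yields
\begin{equation}\label{eq:halting}
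\sum_{M\text{ halts}}c_{J_M}\le\omega|X|+\bad(X).
\end{equation}
If $M$ does not halt, then \eqref{eq:recursion}, Lemma~\ref{lem:testers}, and the choice of $d_M$ give
\[
c_{J_M}\le2^{-d_M}c_{j_M}+\sum_{j_M<j\le J_M}e_j\le2^{-M}\bad(X)+\sum_{j_M<j\le J_M}e_j.
\]
These intervals are disjoint, so the nonhalting machines contribute at most $2\bad(X)$. Every other point with a reward label is a broken root. Adding these bounds to \eqref{eq:halting} proves \eqref{eq:stability}.

We next construct structures that approach $\omega$. Fix $J$, and call $M$ active if it halts and $J_M\le J$. Choose a satisfying action for each active $M$, and let $D$ be a common multiple of their sizes. Take $D$ complete binary trees with levels $1,\ldots,J$, the leaves being at level one. Give siblings different sides. Set the claim flag precisely on the levels in $[j_M,J_M]$ for active $M$, and set the other flags as $\cL$ requires. Identify the nodes at each active level $j_M$ with disjoint copies of the satisfying action. Fill in all answer bits truthfully. Each node now determines a word of $\cL$. Replace it by a tiled rectangle of area at most $A(j)$, where $j$ is its level.

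Let $h$ and $u$ be the grid moves, and write $(x,t)$ for bottom cell $t$ of node $x$. On tape cells of level at least two, let $p_i$ send $(x,t)$ to cell $t$ of the child of side $i$. That cell exists because every bottom row contains a blank. On tester tapes, put $\sigma_i(x,t)=(\sigma_ix,t)$. On instruction cells, put $g(x,t)=(w'x,t)$, where $w'$ is the current suffix.

There are $n_1=D2^{J-1}$ leaves, and the rectangles have total area at most $Bn_1$. Add filler points until $|X|=Bn_1$. All the maps just defined are partial injections, so we may extend them to permutations. Let $q$ be a single cycle that visits a root of level one exactly every $B$ steps. Conditions \ref{R:grid}--\ref{R:spacing} then hold everywhere, and
\[
\frac{\rew(X)}{|X|}=\frac1B\sum_{M\text{ active}}2^{1-J_M}.
\]
This tends to $\omega$ as $J\to\infty$.

Finally, the binary expansion of $B\omega/2$ has a one exactly at the positions $J_M$ for which $M$ halts. It has infinitely many zeros and ones, so sufficiently accurate approximations determine each digit. Since $J_M$ is computable from $M$, they decide the halting problem.
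\end{proof}

\section{Reward placements and proof of the main theorem}\label{sec:proof}
It remains to turn the reward density into a rate. We add one shape that can occupy rewarded sites. It uses so many sites that violating the rule to make room for it is never profitable.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:rules} to the rule from Theorem~\ref{thm:rule}, with $k=4|W|+1$. Call the resulting shapes ordinary. Add a shape $\star$ whose equivalence relation is equality, so that it occupies $k$ distinct sites. For each ordinary shape without a reward label, add constraints forbidding $\star$ from occupying its center. We claim that the density of this system is $1+\omega/k$.

Consider a packing on $n$ sites with $m_0$ ordinary placements and $m_\star$ placements of shape $\star$. By Lemma~\ref{lem:rules}(b), we have $m_0\le n$, and the ordinary placements form a structure $X$ with $\bad(X)\le|W|(n-m_0)$. The placements of shape $\star$ have disjoint images. Each site that they use is either not an ordinary center or the center of a rewarded placement. By \eqref{eq:stability},
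\[
km_\star\le(n-m_0)+\rew(X)\le\omega n+(4|W|+1)(n-m_0)=\omega n+k(n-m_0).
\]
Thus $m_0+m_\star\le(1+\omega/k)n$.

Conversely, let $X$ be a structure without bad points. After taking $k$ disjoint copies, we may assume that $k$ divides $\rew(X)$. Lemma~\ref{lem:rules}(a) gives $|X|$ ordinary placements on $|X|$ sites. Partition the rewarded sites into groups of $k$, and place $\star$ on each group. This packing has size $|X|+\rew(X)/k$. The ratio $\rew(X)/|X|$ can be arbitrarily close to $\omega$, which proves the claim.

Theorem~\ref{thm:packing} now gives rational $P,Q$ with $N(m,\varepsilon)=\nu(m)$ for $0\le\varepsilon\le\varepsilon_0$, and
\begin{equation}\label{eq:final}
R(P,Q)=1+\frac\omega k=1+\frac1{kB}\sum_{M\text{ halts}}2^{1-J_M}.
\end{equation}
Approximations to this number give approximations to $\omega$, and hence decide the halting problem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:formula}]
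The numbers $m/N(m,0)=m/\nu(m)$ form a computable sequence of lower bounds converging to $R$. A computable bound on the required $m$ would therefore make $R$ computable. So would a computable sequence of upper bounds converging to $R$.

A maximum of the stated kind has such upper bounds. Subdivide $[0,1]^d$ into small cubes, and discard the cubes on which some inequality is certified to fail. Bound the objective on the remaining cubes using its computable modulus of continuity. By compactness, these bounds converge to the maximum as the mesh and the evaluation error tend to zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:robust}]
Let $K$ be the common random variable. Couple the output with $O\sim Q^{\otimes m}$ so that the expected fraction of differing coordinates is at most $\varepsilon$. The relative entropy of the law of $O$ given $K$ with respect to $Q^{\otimes m}$ has mean $I(K;O)\le\varepsilon m$. Marton's inequality \cite{Mar96} states that $\bar d(L,Q^{\otimes m})\le\sqrt{D(L\|Q^{\otimes m})/(2m)}$ for every law $L$. By Jensen's inequality and the triangle inequality, some fixed value of $K$ gives a protocol with $\bar d$-error at most $\varepsilon+\sqrt{\varepsilon/2}\le2\sqrt\varepsilon$.

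In an optimal coupling for this protocol, at least $(1-4\sqrt\varepsilon/\varepsilon_0)m$ coordinates have error probability at most $\varepsilon_0/2$. Those outputs satisfy the hypothesis of Theorem~\ref{thm:packing}(b). Their number is thus the size of a packing on $n$ sites, which is at most $Rn$.
\end{proof}

\end{document}
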